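\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\wt}{wt}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\sC}{\mathsf C}
\newcommand{\sT}{\mathsf T}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{\bfseries Spectral statistics at the origin for polynomials in Ginibre matrices: limit laws and phase transition}
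\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent
We find the limit law of the smallest singular values of a noncommutative polynomial in independent complex Ginibre matrices. Each irreducible factor is subcritical, critical or supercritical, and we assume only that no critical factor is repeated. The scale is $N^{-1/2-\gamma}$, where $\gamma\in\frac14\mathbb Z$ is a weighted pole order of the inverse. The limit is built from Bessel and Pearcey-type processes joined by Gaussian matrices. In particular, the Meijer $G$-kernel and the critical kernel known for exactly solvable products also govern products of general irreducible polynomials in the same matrices.
\end{abstract}

\section{Introduction and main results}

\subsection{Motivations}

Let $X_1,\dots,X_d$ be independent $N\times N$ matrices with i.i.d.\ centred complex Gaussian entries of variance $1/N$. We study the smallest singular values $s_1\le s_2\le\cdots$ of $p(X)$ as $N\to\infty$. Here $p$ is a fixed polynomial in noncommuting variables $x_1,\dots,x_d$, or a square matrix of such polynomials.

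The squared singular values of $X_1\cdots X_M$ are determinantal \cite{AIK,AKW}. Kuijlaars and Zhang \cite{KZ} showed that the points $N^{M+1}s_b^2$ converge to the process with kernel
\begin{equation}\label{meijer}
K_M(x,y)=\int_0^1 G^{1,0}_{0,M+1}\Big({-\atop 0,\dots,0}\Big|ux\Big)\,G^{M,0}_{0,M+1}\Big({-\atop 0,\dots,0}\Big|uy\Big)\,du .
\end{equation}
Forrester and Liu \cite{FL} added a source to one factor and found a phase transition, with a new kernel at the critical value. Liu \cite{Liu} found an analogous transition for
\begin{equation}\label{herm}
W_M=(X_1\cdots X_M)^*H(X_1\cdots X_M),
\end{equation}
where $H$ is a GUE matrix with a source. In our normalisation, the three regimes of \cite{Liu} have the scales $N^{-M-1}$, $N^{-M-3/4}$ and $N^{-M-1/2}$.

These exponents obey one rule: start from $\frac12$, and add $\frac12$, $\frac14$ or $0$ for each subcritical, critical or supercritical factor. The rule and the kernels were read off from exact formulas. Such formulas are not available once a factor is replaced by, say, $X_1X_2+X_2X_1$, or once two factors share a matrix. It is natural to ask which part of the picture belongs to the solvable models and which part is general.

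For general polynomials the literature provides lower bounds $s_1(p(X)-z)\ge N^{-C}$ with no claim of sharpness. These are due to Cook, Guionnet and Husson \cite{CGH} in degree two and to Han \cite{Han1} in all degrees; see also \cite{CKMYZ,Han2}. Guionnet, Huang and Wang \cite{GHW} proved bulk universality for noncomposite self-adjoint polynomials in Wigner matrices outside a finite set of energies. Their stability analysis uses irreducibility of the linearisation, which fails where the polynomial factorises. For block matrices without a constant term, lengths of chains are known to determine the singularity of the limiting density in several classes \cite{Kar,KR}, and microscopic limits in some Gaussian cases are studied in \cite{EK}.

Our goal is to give the exact scale and the limit law for general polynomials, in all three regimes.

\subsection{Main results}

A \emph{pencil} of size $k$ is an expression $L=a_0+\sum_{j=1}^da_jx_j$ with $a_j\in M_k(\C)$, and $L(X)=a_0\otimes I+\sum a_j\otimes X_j$. Pencils $L$ and $\alpha L\beta$ with $\alpha,\beta\in GL_k(\C)$ are \emph{equivalent}. For a subspace $\cK\subset\C^k$ put $L\cK=\sum_{j\ge0}a_j\cK$. A nonzero pencil is \emph{irreducible} if $\dim L\cK>\dim\cK$ whenever $0\ne\cK\ne\C^k$. Write
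\[
\eta(Q)=\sum_{j\ge1}a_jQa_j^*,\qquad \eta^*(Q)=\sum_{j\ge1}a_j^*Qa_j .
\]
Set $\kappa(L)=0$ if $a_0$ is singular. Otherwise let $\kappa(L)^{-2}$ be the spectral radius of $Q\mapsto a_0^{-1}\eta(Q)a_0^{-*}$. We call $L$ \emph{subcritical}, \emph{critical} or \emph{supercritical} according as $\kappa<1$, $\kappa=1$ or $\kappa>1$. Since $\kappa(z-x_1)=|z|$, this number plays the role of the strength of the source.

For a power series $b$, let $\|b\|$ be the $\ell^2$ norm of its coefficients and $b_{(t)}$ its part of degree $t$. Let $\cA$ be the algebra of rational power series with $\limsup_t\|b_{(t)}\|^{1/t}<1$. A rational series lies in a finite-dimensional space that is stable under deleting first or last letters. It follows that $\cA$ is the span of the entries of inverses of supercritical pencils.

Let $P$ be a square matrix of polynomials that is invertible at some tuple of matrices. It can be linearised as $P\oplus I=U\mathbf LV$, where $U,V$ are invertible over the polynomial ring and $\mathbf L$ is a block triangular pencil with irreducible diagonal blocks. The nonconstant diagonal blocks are the \emph{factors} of $P$. An irreducible polynomial $p$ has exactly one factor $L$, so that $p\oplus I=U(L\oplus I)V$ for some such $U,V$; see \cite{Cohn} and \cite[Section 2]{HKV}. Hence $\kappa(p):=\kappa(L)$ vanishes if $p(0)=0$, and otherwise
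\begin{equation}\label{radius}
\kappa(p)^{-1}=\limsup_{t\to\infty}\|(1/p)_{(t)}\|^{1/t}.
\end{equation}

An \emph{admissible expression} is a finite sum of terms
\begin{equation}\label{term}
B_tL_t^{-1}B_{t-1}\cdots B_1L_1^{-1}B_0,\qquad t\ge0 .
\end{equation}
The $B_s$ are matrices over $\cA$, and the $L_s$ are irreducible and subcritical or critical. We also require that, for some fixed ordering of the equivalence classes of critical pencils, the critical pencils in each term occur in strictly increasing order. If the critical factors of $P$ are pairwise inequivalent, then inverting $\mathbf L$ gives an admissible expression for $P^{-1}$.

Give weight $\frac12$ to a subcritical pencil and $\frac14$ to a critical one. The weight of a term is the sum of the weights of its pencils. The \emph{pole order} $\gamma(R)$ of a matrix $R$ of rational functions is the minimum, over admissible expressions for $R$, of the largest weight of a term.

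To describe the limits, let $D^{\rm sub}$ and $D^{\rm crit}$ be the random diagonal operators on $\ell^2$ whose entries are the limits in law of the decreasing singular values of $N^{-1}X_1^{-1}$ and $N^{-3/4}(I-X_1)^{-1}$. We shall see that these limits exist in $\ell^2$. Their inverse squares form the Bessel process and, up to scale, the Pearcey-type hard edge process that is the one-factor case of \cite{FL}.

Take a finite directed multigraph whose vertices are labelled subcritical or critical. Place a copy $D_i$ of the corresponding operator at each vertex $i$, and an infinite matrix $G_\alpha$ of standard complex Gaussians on each arrow $\alpha$, all independent. A path $\pi$ through $i_1,\dots,i_t$ along $\alpha_2,\dots,\alpha_t$ defines the Hilbert--Schmidt operator
\[
\sT_\pi=D_{i_t}G_{\alpha_t}D_{i_{t-1}}\cdots G_{\alpha_2}D_{i_1}.
\]

\begin{thm}[Limit law]\label{main}
Let $R$ have an admissible expression, and let $\gamma=\gamma(R)$. If $\gamma=0$, then $\|R(X)\|_{\rm op}\le C$ with probability tending to one. If $\gamma>0$, there are a multigraph whose vertices are pencils of the expression, and deterministic matrices $c_\pi$ indexed by its paths of weight $\gamma$, such that the decreasing singular values of $N^{-1/2-\gamma}R(X)$ converge in law, in $\ell^2$, to those of
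\[
\sT=\sum_\pi c_\pi\otimes\sT_\pi .
\]
Almost surely $\sT$ has infinite rank.

In particular, suppose that the critical factors of $P$ are pairwise inequivalent and that not all factors are supercritical. Then $\gamma=\gamma(P^{-1})>0$, and the numbers $N^{1/2+\gamma}s_b(P(X))$, $b=1,2,\dots$, converge jointly in law to positive finite limits.
\end{thm}

The second result says exactly when the additive rule holds for distinct factors, and identifies the kernels. Every nonzero polynomial can be written as
\begin{equation}\label{fact}
p=q_0p_1q_1\cdots p_Mq_M,\qquad q_i^{-1}\in\cA,\quad p_i\text{ irreducible},\quad\kappa(p_i)\le1 .
\end{equation}

\begin{thm}[Phase transition for products of polynomials]\label{prod}
In \eqref{fact}, let $M_c$ of the $p_i$ be critical, and suppose that no two of the functions $\det p_i(X)$ are proportional for all $N$. Then $\gamma(p^{-1})=M/2-M_c/4$ if and only if
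\begin{equation}\label{link}
q_i^{-1}\notin p_{i+1}\cA+\cA p_i\qquad(1\le i<M),
\end{equation}
and otherwise $\gamma(p^{-1})$ is smaller. Assume \eqref{link}. For $M\ge1$, the operator $\sT$ can be taken to be a positive multiple of $D_MG_M\cdots G_2D_1$. With a suitable constant $c>0$ the following hold.

(i) If $M\ge1$ and $M_c=0$, the points $cN^{M+1}s_b^2$ converge to the determinantal process with kernel \eqref{meijer}.

(ii) If $M_c=1$, the points $cN^{M+1/2}s_b^2$ converge to the determinantal process with the critical kernel of \cite{FL}, that is, to the hard edge limit of $X_1\cdots X_{M-1}(I-X_M)$.

(iii) If $M=0$, then $s_1\ge c$ with probability tending to one.
\end{thm}

\begin{remark}
Condition \eqref{link} holds if $p_i(0)=p_{i+1}(0)=0$. So every product of $M$ distinct irreducible polynomials without constant term has the Meijer $G$ limit. The condition is empty for $M=1$. So every irreducible polynomial has a Bessel limit, a Pearcey-type limit or a spectral gap, according as $\kappa(p)<1$, $\kappa(p)=1$ or $\kappa(p)>1$.
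\end{remark}

\begin{remark}
Subcritical factors may be repeated in Theorem \ref{main}, but critical ones may not. We do not treat a double scaling window around $\kappa=1$, non-Gaussian entries, or adjoints beyond Proposition \ref{hermprop}.
\end{remark}

The proof applies $R(X)$ to finitely many random vectors, solving one linear system at a time. Recovering singular values from such samples goes back to Olshanski and Vershik \cite{OV} and to Tao and Vu \cite{TV}. Successive conditioning of a Gaussian matrix is Bolthausen's method \cite{Bol}; here each solve also reweights the matrix by a determinant. For Kac--Rice formulas in non-Hermitian random matrix theory see Fyodorov \cite{Fyo}. Identity \eqref{dual} is the usual fermionic duality, and Proposition \ref{normal} is a variant of Gurvits' operator scaling \cite{Gur}. The product of $D^{\rm sub}$ with an independent Gaussian matrix appears in Vianna's work on ratios of matrices \cite{Via}.

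Section \ref{s2} contains the exact formulas. Section \ref{s3} analyses a single solve in each regime and proves the two theorems. Section \ref{s4} gives examples and returns to \eqref{herm}.

\section{Moments of determinants and a Kac--Rice density}\label{s2}

Put $\eps=N^{-1/4}$. All dimensions other than $N$ stay bounded. Inner products are linear in the second argument, and matrix norms are Hilbert--Schmidt unless marked otherwise. We view $w\in\C^k\otimes\C^N$ as a $k\times N$ matrix, call its rows its \emph{components}, and put $Q(w)=ww^*$. Projections $P_\cU$ onto subspaces of $\C^N$ act on each component, and $L$ often stands for $L(X)$. For random quantities, $O(1)$ means tight and $o(1)$ means tending to zero in probability.

We use Schur's lemma in the following form. If $L,L'$ are irreducible and $\alpha a_j=a_j'\beta$ for all $j\ge0$, then $\alpha,\beta$ are both zero or both invertible. This follows by comparing ranks in $L\ker\beta\subset\ker\alpha$ and $L'\operatorname{im}\beta\subset\operatorname{im}\alpha$. If $L=L'$, subtracting an eigenvalue shows that $\alpha=\beta$ is scalar.

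\subsection{Normal forms}

For $Q,S>0$ with $S\ge\eta(Q)$, put
\[
\Phi(S,Q)=\log\det S-\log\det Q+\Tr(S^{-1}a_0Qa_0^*)-\Tr(a_0a_0^*).
\]

\begin{prop}\label{normal}
A nonconstant irreducible pencil satisfies $\eta(I)>0$, $\eta^*(I)>0$ and
\begin{equation}\label{coerc}
\Phi(S,Q)\ge\log\big(\|S\|/\lambda_{\min}(Q)\big)-C .
\end{equation}
Every irreducible subcritical or critical pencil, and every supercritical pencil, is equivalent to one in the corresponding normal form below, with $T,T'>0$.
\begin{itemize}
\item[(sub)] $\eta(I)=I$ and $\eta^*(T')=T$, where $T=I-a_0^*a_0$ and $T'=I-a_0a_0^*$.
\item[(crit)] $a_0=I$, $\eta(I)=I$, $\eta^*(T)=T=T'$, $\Tr T^2=1$, and $\eta$ fixes only scalars.
\item[(sup)] $a_0=I$, $\eta(I)<I$ and $\eta^*(T)<T=T'$.
\end{itemize}
In the form (sub), $\Phi\ge0$, with equality only if $S=Q$ is scalar. Moreover the Hessian of $Q\mapsto\Phi(\eta(Q),Q)$ at $I$ is positive definite on traceless Hermitian matrices.
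\end{prop}

\begin{proof}
A common right or left null vector of $a_1,\dots,a_d$ would give a line or a hyperplane violating irreducibility. Hence $\eta^*(I),\eta(I)>0$.

Let $S'=S+a_0Qa_0^*$, and order eigenvalues decreasingly. For $1\le s<k$ we have $Q\ge\lambda_s(Q)P_\cK$ with $\dim\cK=s$. Irreducibility and compactness of the Grassmannian then give $\lambda_{s+1}(S')\ge c\lambda_s(Q)$. Also $\lambda_1(S')\ge c\|S\|$. Since $\log\det S+\Tr(S^{-1}a_0Qa_0^*)\ge\log\det S'$, we get \eqref{coerc}.

Let $L$ be subcritical. By \eqref{coerc} and scale invariance, $\Phi$ attains its minimum. After an equivalence it does so at $S=Q=I$. In the variables $Q$ and $S-\eta(Q)\ge0$, the first order conditions are
\[
T'\ge0,\qquad \eta^*(T')=T,\qquad \Tr T'(I-\eta(I))=0 .
\]
They imply $L\ker T\subset\ker T'$, and the two kernels have the same dimension. So $T=0$ or $T>0$. If $T=0$, then $a_0$ is unitary and $\eta(I)\le I$, whence $\kappa\ge1$. Therefore $T,T'>0$ and $\eta(I)=I$.

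Let $\sigma_\alpha$ and $\lambda_\beta$ be the eigenvalues of $S$ and $Q$, with unit eigenvectors $u_\alpha$ and $v_\beta$. With $\phi(t)=t-1-\log t$, the form (sub) gives
\[
\Phi=\Tr T'\big(\log S-\eta(\log Q)\big)+\sum_{\alpha,\beta}|\la u_\alpha,a_0v_\beta\ra|^2\phi(\lambda_\beta/\sigma_\alpha).
\]
Both terms are nonnegative, the first by operator monotonicity and concavity of the logarithm. If the first vanishes, then $S=\eta(Q)$ and $\log S=\eta(\log Q)$. Equality in the scalar Jensen inequality for the unit vectors $(a_j^*u_\alpha)_{j\ge1}$ then gives $Sa_j=a_jQ$ for $j\ge1$. If the second vanishes, then $Sa_0=a_0Q$. Schur's lemma settles the equality case. For $Q=e^Y$ and $S=\eta(Q)$, the quadratic part in $Y$ is
\[
\tfrac12\sum_{j\ge1}\|T'^{1/2}(a_jY-\eta(Y)a_j)\|^2+\tfrac12\|a_0Y-\eta(Y)a_0\|^2 ,
\]
which vanishes only for scalar $Y$.

In the other two cases we may take $a_0=I$. In the critical case $\eta$ is an irreducible positive map. Its spectral radius $1$ is therefore a simple eigenvalue of $\eta$ and $\eta^*$, with positive definite eigenvectors \cite{EHK}, and a similarity gives (crit). In the supercritical case, conjugate by the square root of $\sum_t\eta^t(I)$, and then take $T=\sum_t\eta^{*t}(I)$.
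\end{proof}

In all three forms, $\tilde a_j=T'^{1/2}a_jT^{-1/2}$ satisfies $\tilde a_0=a_0$ and $\sum_{j\ge1}\tilde a_j^*\tilde a_j\le I$. In the forms (sub) and (crit), complete $\mathbf a=(a_1,\dots,a_d)$ to a unitary matrix by $(d-1)k$ further rows $\mathbf b=(b_1,\dots,b_d)$, and put $\Lambda=\sum b_jx_j$. Then
\begin{equation}\label{xj}
x_jI=a_j^*(L-a_0)+b_j^*\Lambda .
\end{equation}

\subsection{Moments of determinants}

Fix pairwise inequivalent irreducible pencils $L_1,\dots,L_n$ in the form (sub) or (crit), and one pencil $L_*$ in the form (sup). The index $l$ runs over $1,\dots,n,*$. Let $k_l$ be the size of $L_l$, and fix integers $r_l\ge0$.

Let $\cU\subset\C^N$, and let $V_l$ be a linear map from $\C^{k_l}\otimes\cU$ to $\C^{k_l}\otimes\C^N$, viewed as a list of columns in an orthonormal basis. Let $L_l[V_l]$ agree with $V_l$ on $\C^{k_l}\otimes\cU$ and with $L_l(X)$ on the orthogonal complement. Define
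\[
h(V)=\frac1{\Omega_N}\,\E\prod_l|\det L_l[V_l]|^{2r_l},\qquad
\Omega_N=e^{N\sum_lr_l(\|a_0^{(l)}\|^2-k_l)}\,N^{\frac12\sum_{l\ \rm sub}r_l^2}.
\]
For critical $l$, let $\cC_l\subset\C^{k_l}\otimes\cU$ have dimension $r_l$, and put
\[
|V|=\sum_l\|V_l\|+\eps^{-1}\sum_{l\ \rm crit}\|P_{\cC_l}V_l\| .
\]
By the \emph{Gram matrix of $V$} we mean that of an orthonormal basis of $\cU$ together with the components of all columns of $V$. Finally, for $r\times r$ matrices $\sC$, put
\[
\mathcal P_r(\sC)=\int_{M_r(\C)}e^{-\frac12\Tr(YY^*)^2}\det(\sC\sC^*\otimes I+I\otimes YY^*)\,dY .
\]

\begin{prop}\label{moments}
(i) We have $h(V)\le C(1+|V|)^C$. For bounded $|V|$, and with the $\cC_l$ fixed relative to the basis of $\cU$, $h$ is a function of the Gram matrix of $V$ and of the $\eps^{-1}P_{\cC_l}V_l$ that is continuous uniformly in $N$.

(ii) Let $|V|$ be bounded, let $i$ be critical, and put $r=r_i$. Suppose that $V_i$ has columns $f_1,\dots,f_r$, and that $\cC_i$ has a basis $\phi_1,\dots,\phi_r$, such that
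\[
P_\cU f_a=O(\eps),\quad \la f_a,Tf_b\ra=\delta_{ab},\quad \la\phi_a,\phi_b\ra=\delta_{ab}+o(1),\quad \la f_a,\phi_b\ra=\eps\,\sC_{ab}+o(\eps).
\]
Then $h(V)=h'\,\mathcal P_r(\sC)+o(1)$. Here $h'$ is a bounded function, continuous uniformly in $N$, of the Gram matrix of $V$ and the $\phi_b$, and of the $\eps^{-1}P_{\cC_l}V_l$ with $l\ne i$.
\end{prop}

\begin{proof}
In this proof $a_j,\tilde a_j,T,T',\eta,V$ refer to the direct sum $\mathbf L$ in which $L_l$ is repeated $r_l$ times. Let $m$ be its size. Let $Z$ be an $m\times m$ matrix of i.i.d.\ complex Gaussians of variance $1/N$, and put $\sigma=T^{-1/2}Z$ and $\tau=Z^*T^{1/2}$. Choose $\cU''\supset\cU$, of bounded dimension $K''$, containing the components of all columns of $V$. Let $P$ project onto $\cU''\ominus\cU$. Let $A$ be the operator on $\C^m\otimes\cU''$ that equals $V$ on $\C^m\otimes\cU$ and $a_0\otimes P$ on the complement. Then
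\begin{equation}\label{dual}
\Omega_Nh(V)=\E\big[(\det B)^{N-K''}\det\mathsf M\big],\qquad
B=\begin{pmatrix}a_0&-\eta(\sigma)\\ \tau&a_0^*\end{pmatrix},\quad
\mathsf M=\begin{pmatrix}A&-\eta(\sigma)\otimes I\\ \tau\otimes P&A^*\end{pmatrix}.
\end{equation}
Indeed, the left side is the mean determinant of $\mathbf L[V]\oplus\mathbf L[V]^*$. Averaging over a centred Gaussian matrix $\mathsf g$ amounts to applying $\exp(\frac12\sum\E[\mathsf g_{\mu\nu}\mathsf g_{\mu'\nu'}]\partial_{\mu\nu}\partial_{\mu'\nu'})$ to the determinant. Now $\partial_{\mu\nu}\partial_{\mu'\nu'}\det=-\partial_{\mu\nu'}\partial_{\mu'\nu}\det$ and $\E\sigma_{ab}\tau_{ce}=\delta_{ae}\delta_{bc}/N$. So the Gaussian diagonal blocks may be replaced by the off-diagonal blocks $-\eta(\sigma)\otimes I$ and $\tau\otimes P_{\cU^\perp}$. This gives \eqref{dual}.

Put $\Theta(Z)=\sum_{j\ge1}\tilde a_jZa_j^*$. The matrix $B$ has the same determinant as
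$\tilde B=\left(\begin{smallmatrix}a_0&-\Theta(Z)\\ Z^*&a_0^*\end{smallmatrix}\right)$.
Apply $\log s\le\frac12(s^2-1)-\frac12(s-1)^2$ to the singular values of $\tilde B$. This gives
\[
\log|\det B|-\|Z\|^2\le\|a_0\|^2-m-\rho(Z),\qquad
2\rho(Z)=\|Z\|^2-\|\Theta(Z)\|^2+\sum_b(s_b(\tilde B)-1)^2 .
\]
With sums over $j\ge1$ and $\Theta=\Theta(Z)$,
\[
\|Z\|^2-\|\Theta\|^2=\Tr Z^*\big(I-\textstyle\sum\tilde a_j^*\tilde a_j\big)Z+\sum\|\tilde a_jZ-\Theta a_j\|^2+\Tr\Theta(I-\eta(I))\Theta^*\ge0 .
\]
Two blocks of $\tilde B\tilde B^*-I$ are $a_0Z-\Theta a_0$ and $Z^*Z+a_0^*a_0-I$.

Consider the nonnegative quadratic form $\|Z\|^2-\|\Theta\|^2+\|a_0Z-\Theta a_0\|^2$. On its kernel, $\tilde a_jZ=\Theta a_j$ for all $j\ge0$. The supercritical rows of $Z$ and the supercritical columns of $\Theta$ vanish there, and hence so do the supercritical columns of $Z$. By Schur's lemma the kernel consists of the matrices $\bigoplus_{l\ne*}T_l^{1/2}\otimes Y_l$ with $Y_l\in M_{r_l}(\C)$. Write a general $Z$ as such a matrix plus an orthogonal part $Z'$. On bounded sets,
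\[
\rho(Z)\ge c\Big(\|Z'\|^2+\sum_{\rm sub}\|Y_l^*Y_l-I\|^2+\sum_{\rm crit}\|Y_l\|^4\Big),
\]
and $\rho(Z)\ge c\|Z\|^2$ for large $Z$.

Let $\mathcal Z$ be the zero set of the last bracket, a product of unitary groups. Rescale the critical $Y_l$ by $\eps$ and all other directions normal to $\mathcal Z$ by $\eps^2$. The Gaussian normalisation of $Z$ and the Jacobian together contribute $N^{\frac12\sum_{l\ne*}r_l^2}$, up to a constant.

Put $\mathsf n=2\sum_{\rm crit}r_l^2$. If $Z\in\mathcal Z$ and all $P_{\cC_l}V_l$ vanish, then $\mathsf M$ has corank at least $\mathsf n$. So in general $|\det\mathsf M|$ is at most $\eps^{\mathsf n}=N^{-\frac12\sum_{\rm crit}r_l^2}$ times a polynomial in $|V|$ and the rescaled variables. This proves the bound in (i). The function $h$ is unitarily invariant, and it is a polynomial of bounded degree in the entries of $V$ and their conjugates. By the bound, its coefficients are bounded once $\eps^{-1}P_{\cC_l}V_l$ are used as coordinates. This proves the continuity.

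For (ii), the same bounds allow dominated convergence in the rescaled variables. We keep the letter $Y_i$ for the rescaled critical variable.

First consider the exponent $N(\|Z\|^2-\log\det B)$. The blocks of $Z$ between different $l$ enter it at least quadratically. So, up to $o(1)$, it depends on $Y_i$ only through the $i$th diagonal block $Z_i$, which contributes
\[
N\big(\|Z_i\|^2-\Tr\log(I+\Theta(Z_i)Z_i^*)\big).
\]
The contraction $\Theta$ fixes $T^{1/2}\otimes Y_i$, and hence so does its adjoint. The quadratic part therefore does not involve $Y_i$. The quartic part is $\frac12\Tr(Y_iY_i^*)^2+o(1)$, because $\Tr T^2=1$.

Next consider $\mathsf M$. It has $\mathsf n$ singular values of size $O(\eps)$. Deleting the $O(\eps^2)$ part of $Z$ thus changes $\det\mathsf M$ by $O(\eps^{\mathsf n+1})$, and it makes $\mathsf M$ block diagonal in $l$. In the $i$th block, let $e_a$ be the basis vector with $V_ie_a=f_a$, and put $n_a=e_a-Pf_a$. Then $An_a=P_\cU f_a=O(\eps)$ and $A^*\phi_b=O(\eps)$. So the rows indexed by $(\phi,n)\otimes\C^r$ and the columns indexed by $(n,\phi)\otimes\C^r$ are $O(\eps)$. They meet in
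\[
\eps\begin{pmatrix}\sC^*\otimes I&-I\otimes Y_i\\ I\otimes Y_i^*&\sC\otimes I\end{pmatrix}+o(\eps).
\]
To leading order, the determinant of the block is therefore $\eps^{2r^2}\det(\sC\sC^*\otimes I+I\otimes Y_iY_i^*)$ times a complementary minor, which is a continuous function of the Gram matrix. The integral over $Y_i$ now splits off and gives $\mathcal P_r(\sC)$.
\end{proof}

\subsection{The density of a solution}

A \emph{state} consists of a $\sigma$-field $\cF$, integers $r_l$, and $\cF$-measurable subspaces $\cU\subset\cU'$ of bounded dimensions $K\le K'$. On an $\cF$-measurable event of probability tending to one, we require two things:
\begin{itemize}
\item each $X_j|_\cU$ is $\cF$-measurable and has range in $\cU'$;
\item given $\cF$, the law of $X|_{\cU^\perp}$ is the Gaussian law reweighted by $\prod_l|\det L_l|^{2r_l}$.
\end{itemize}
Let $\Delta$ be the normalising constant of this reweighting, and put $\cR_l=L_l(\C^{k_l}\otimes\cU)$. If $V_l$ is a basis of $\cR_l$ and $L_l=V_lJ_l$ on $\C^{k_l}\otimes\cU$, then
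\begin{equation}\label{Delta}
\Delta=\Omega_Nh(V)\prod_l|\det J_l|^{2r_l}.
\end{equation}
The state is \emph{good} if there are $\cF$-measurable $V_l$ and $\cC_l$, with $J_*=I$, such that $|V|+1/h(V)=O(1)$. A state with $\cU=0$ and all $r_l=0$ is good.

Let $L=L_i$ have size $k$, let $f\in\C^k\otimes\cU'$ be $\cF$-measurable, and put $w=L^{-1}f$. Decompose $w=y+w_1+w_2$ along $\cU$, $\cU'\ominus\cU$ and $\cU'^\perp$. Put
\[
g=f-Ly,\quad Q_2=Q(w_2),\quad Q=Q(w_1)+Q_2,\quad S=\eta(Q),\quad u=Q^{-1/2}(w_1+w_2),
\]
and $\Xi=(X_1u;\dots;X_du)\in\C^{dk}\otimes\C^N$. To \emph{solve} $Lw=f$ means to reveal $w$ and $\Xi$, add the components of $u$ to $\cU$, add those of $u$ and $\Xi$ to $\cU'$, and increase $r_i$ by one. A superscript $+$ refers to the new state.

\begin{prop}\label{KR}
On the event $\{Q_2>0,\ S>0\}$, solving $Lw=f$ produces a state. Given $\cF$, the revealed data have the law
\begin{equation}\label{density}
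c_N\,e^{N(k-\|a_0\|^2)}\frac{\Delta^+}{\Delta}\,(\det Q_2)^{-K'-k}e^{-N\Psi}\,dy\,dw_1\,dQ_2\,d\nu,
\end{equation}
where $c_N\asymp N^{kK'+k^2/2}$ and
\[
\Psi=\Phi(S,Q_2)+\|S^{-1/2}(g-a_0w_1)\|^2 .
\]
Under the probability measure $\nu$, the vector $w_2$ is uniformly distributed given $Q_2$, and
\begin{equation}\label{Xi}
\Xi=\mathbf a_Q^*S^{-1}\big(g-a_0(w_1+w_2)\big)+(I-\mathbf a_Q^*S^{-1}\mathbf a_Q)\Xi^0,\qquad \mathbf a_Q=(a_1Q^{1/2},\dots,a_dQ^{1/2}).
\end{equation}
Here $\Xi^0$ is independent of $w_2$ and has i.i.d.\ Gaussian entries of variance $1/N$. If $L$ is irreducible, $f\notin\cR_i$ and $N$ is large, the event above has conditional probability one.
\end{prop}

\begin{proof}
Let $\E_0$ be the unweighted Gaussian expectation over $X|_{\cU^\perp}$. For fixed $w$ with $S>0$, the vector $Lw$ has a Gaussian density, whose value at $f$ is
\[
p_w=(N/\pi)^{kN}(\det S)^{-N}\exp\big(-N\|S^{-1/2}(g-a_0w_1-a_0w_2)\|^2\big).
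\]
The Kac--Rice formula, that is, the coarea formula for the two projections of $\{(w,X):Lw=f\}$, reads
\[
\E_0\big[\varphi(L^{-1}f,X);\,S>0\big]=\int_{S>0}p_w\,\E_0\big[\varphi(w,X)|\det L|^2\bigm|Lw=f\big]\,dw
\]
for $\varphi\ge0$. The condition $Lw=f$ is the linear condition $\mathbf a_Q\Xi=g-a_0(w_1+w_2)$. It gives \eqref{Xi} and leaves $X$ Gaussian on $(\cU^+)^\perp$. Including the weight in $\varphi$ gives the new state and the factor $\Delta^+/\Delta$. The image of $dw_2$ under $w_2\mapsto Q_2$ is a constant multiple of
\[
\pi^{kN}(\det Q_2)^{N-K'-k}dQ_2\Big/\prod_{s=1}^k(N-K'-s)! .
\]
Stirling's formula now gives \eqref{density}.

Let $L$ be irreducible and $f\notin\cR_i$, so that $Q\ne0$. Suppose that $Q$ has range $\cK\ne\C^k$. Put $\cK'=\sum_{j\ge1}a_j\cK$ and $k'=\dim\cK'$. For a given such $w$, the equation $Lw=f$ imposes $k'N$ independent affine conditions on $X$. It can hold only if $w_2\in(\cK\cap a_0^{-1}\cK')\otimes\C^N$, and by irreducibility this intersection has dimension at most $k'-1$. The tuples $X$ concerned therefore have codimension at least $N-C$. So almost surely $Q>0$, hence $S>0$, and then $Q_2>0$ by absolute continuity.

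The same count with $\cU'=0$ and $f=0$, counting $w$ projectively when $\cK=\C^k$, shows that $L(X)$ is almost surely invertible for large $N$.
\end{proof}

\section{Scaling limits at the origin}\label{s3}

\subsection{One solve in each regime}

Call a finite family of vectors \emph{fresh} if its Gram matrix is $I+o(1)$ and its projections on the current $\cU'$ are $o(1)$. For $L$ in the form (sub) or (crit), define an inner product by
\begin{equation}\label{star}
\|g\|_*^2=\|P_\cU g\|^2+\la g,(T'\otimes P_{\cU^\perp})g\ra .
\end{equation}

\begin{prop}\label{steps}
Start from a good state, and let $u$, $f$, $f_a$ below be $\cF$-measurable. Each of the following operations gives a good state.

(0) Add a unit vector $u\in\cU'\ominus\cU$ to $\cU$ and reveal $\Xi=(X_ju)_j$. The vectors $X_ju$ are fresh.

(i) Let $L=L_i$ be subcritical. Solve $Lw=f$, where $\|f\|_*=1$ and $f$ is $*$-orthogonal to $\cR_i$. Then
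\[
N^{-1/2}L^{-1}f=\mathsf s^{-1}\big(v-N^{-1/2}L^{-1}\zeta\big),\qquad \zeta\in\cR_i,\quad \mathsf s>0 .
\]
Given $\cF$, up to $o(1)$ in total variation, $\mathsf s^2$ has the Gamma law of shape $r_i+1$ and $\zeta$ is an independent standard complex Gaussian vector in $(\cR_i,\|\cdot\|_*)$.

(ii) Let $L=L_i$ be critical with $r_i=0$, and let the compression of $L$ to $\C^k\otimes\cU$ have inverse $O(1)$. Solve successively for $f_1,\dots,f_r\in\C^k\otimes(\cU'\ominus\cU)$ with $\la f_a,Tf_b\ra=\delta_{ab}$. Then
\[
\eps L^{-1}(f_1,\dots,f_r)=(v_1,\dots,v_r)\,\sC^{-1}+o(1),
\]
where $\sC$ is upper triangular with positive diagonal. Given $\cF$, up to $o(1)$ in total variation, $\sC$ has the following law. Given the earlier columns $\sC_1,\dots,\sC_{s-1}$, its $s$th column $c\in\C^{s-1}\times(0,\infty)$ has density proportional to
\begin{equation}\label{critlaw}
c_s^{2s-1}\exp\Big(-\sum_{b<s}|\la\sC_b,c\ra|^2-\tfrac12\|c\|^4\Big)\mathcal P_s(\sC^{(s)}),
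\end{equation}
where $\sC^{(s)}$ is the leading $s\times s$ block.

(iii) Solve $L_*w=f$, assuming that the compression of $L_*$ to $\C^k\otimes\cU$ has inverse $O(1)$ and that $\|w\|+\|Q_2^{-1}\|+\|S^{-1}\|=O(1)$.

In (i) and (ii), each new vector $v$ satisfies $Lv=o(1)$. The components of all the $v$ and $\Lambda v$ form a fresh family, and those of the $v$ span $\cU^+\ominus\cU$.
\end{prop}

\begin{proof}
We may work on $\cF$-measurable events on which the $O(1)$ quantities of the state are bounded by a constant. Unless stated otherwise, $\cC_l$ is kept, and $V_l^+$ is $V_l$ followed by the restriction of $L_l$ to $\C^{k_l}\otimes(\cU^+\ominus\cU)$. With this choice $|\det J_l|$ is unchanged, and
\begin{equation}\label{Vplus}
|V^+|\le C\big(1+\|\Xi\|+\eps^{-1}\|P_\cU\Xi\|\big).
\end{equation}

\emph{Part (0).} The conditional law of $\Xi$ has density $h(V^+)/h(V)$ with respect to the Gaussian law. By Proposition \ref{moments}(i) and \eqref{Vplus}, this density is bounded in $L^2$. So the $X_ju$ are fresh and $|V^+|=O(1)$. Also $h(V^+)<\delta$ has conditional probability at most $C\delta$.

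\emph{Part (iii).} Here $\Delta^+/\Delta=h(V^+)/h(V)$. Restrict to the event where the assumed bounds hold with a fixed constant. There
\[
\Psi\ge c\big(\|f-L_*y-w_1\|^2+\|Q_2-\eta(Q)\|^2\big).
\]
Take these two differences as new variables. This change of variables is injective and triangular, and its Jacobian is bounded below, because the compression and $I-\eta$ are invertible. So \eqref{density} is at most $h(V^+)$ times a measure of bounded mass. Under that measure, $\|\Xi\|$ and $N^{1/2}\|P_\cU\Xi\|$ have bounded moments by \eqref{Xi}. We conclude as in part (0).

\emph{Preparation for (i) and (ii).} Write $w_1+w_2=v/t$ with $t>0$ and $\|v\|^2=k$. The function $\Psi$ and formula \eqref{Xi} are scale invariant. So we may redefine $Q=Q(v)$, $v'=P_{\cU'}v$, $Q_2=Q-Q(v')$ and
\[
g=Lv=tf+g',\qquad g'=-tLy\in\cR_i .
\]
Form $V_i^+$ from $V_i$, the column $f$, and the restriction of $L$ to the orthogonal complement of $v$ in $\C^k\otimes(\cU^+\ominus\cU)$. Then $|\det J_i^+|=|\det J_i|\,t/\sqrt k$. Also
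\[
dy=|\det J_i|^{-2}\det(V_i^*V_i)^{-1}t^{-2kK}dg' .
\]
Insert this and \eqref{Delta} in \eqref{density}. With $s=r_i+1$, the law becomes
\begin{equation}\label{polar}
\frac{c_N'\,h(V^+)}{h(V)\det(V_i^*V_i)}\;t^{2s-1}(\det Q_2)^{-K'-k}e^{-N\Psi}\,dt\,dg'\,dv'\,dQ\,d\nu,\qquad \Tr Q=k .
\end{equation}
Here $c_N'\asymp N^{kK'+k^2/2+s-1/2}$ in the subcritical case, and $c'_N\asymp N^{kK'+k^2/2}$ in the critical case.

We claim that $\Psi\ge0$ vanishes only at $(g,v',Q)=(0,0,I)$. In the subcritical case, $\Psi=0$ forces $S=Q_2$ to be scalar by Proposition \ref{normal}, so $\eta(Q(v'))=0$ and $v'=0$. In the critical case, it forces $\eta(Q)=Q-Q(v')$, and pairing with $T$ gives $v'=0$. In both cases $Q=I$ and $g=0$ follow.

By \eqref{coerc}, $\Psi\ge\log\|Q_2^{-1}\|+c\|g\|^2-C$. By Proposition \ref{moments} and \eqref{Xi}, $\int h(V^+)\,d\nu\le N^C(1+\|g\|+\|Q_2^{-1}\|)^C$. In both parts $\det(V_i^*V_i)$ and the distance from $f$ to $\cR_i$ will be bounded below. So the complement of any neighbourhood of $(0,0,I)$ has exponentially small mass.

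As $(g,v',Q)\to(0,0,I)$, formula \eqref{Xi} gives
\begin{equation}\label{Xilim}
\Xi=-\mathbf a^*a_0v+\mathbf b^*\mathbf b\,\Xi^0+o(1).
\end{equation}
This yields the last assertions of the proposition. It also shows that the Gram matrix of $V^+$ is within $o(1)$ of an $\cF$-measurable matrix.

\emph{Part (i).} Take $V_i$ orthonormal, which lowers $h(V)$ by at most a constant factor. Near its zero, up to third order,
\[
\Psi=\Phi(\eta(Q),Q)+\|v'-a_0^*P_{\cU^\perp}g\|^2+t^2+\|g'\|_*^2 .
\]
The quadratic part is positive definite by Proposition \ref{normal}. Rescale $t,g',v',Q-I$ by $N^{-1/2}$, which cancels the power of $N$ in $c_N'$. We have $\eps^{-1}P_\cU\Xi=o(1)$. So Proposition \ref{moments}(i) gives $h(V^+)=h_0+o(1)$, with $h_0$ measurable for $\cF$ and with polynomial domination.

By dominated convergence, \eqref{polar} is within $o(1)$ in total variation of a multiple of a fixed Gaussian-type law. Under that law, $\mathsf s=\sqrt Nt$ and $\zeta=\sqrt Ng'$ have density proportional to $\mathsf s^{2s-1}e^{-\mathsf s^2-\|\zeta\|_*^2}$. The multiple is comparable to $h_0/h(V)$. Since \eqref{polar} has mass one, $h_0$ is bounded below, and the new state is good.

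\emph{Part (ii).} Let $\cU_0$ and $\cU'_0$ belong to the initial state. Suppose that $s-1$ solves have been made. Let $\cY$ be the orthogonal complement of $v_1,\dots,v_{s-1}$ in $\C^k\otimes\cU$. Take for $V_i$ the columns $f_1,\dots,f_{s-1}$ and $L|_\cY$, and let $\cC_i$ be the span of $Tv_1,\dots,Tv_{s-1}$. We use two induction hypotheses.
\begin{itemize}
\item[(a)] $P_{\cU_0'}v_b=\eps\sum_af_a\sC_{ab}+O(\eps^2)$ and $Q(v_b)=I+O(\eps^2)$ for $b<s$.
\item[(b)] Up to $O(\eps)$, the compression of $L$ to $\C^k\otimes\cU$ is the direct sum of its compression to $\C^k\otimes\cU_0$ and the maps $\beta v_b\mapsto(\beta-\eta(\beta))v_b$, $\beta\in M_k(\C)$.
\end{itemize}
The map $I-\eta$ is a bijection from the traceless matrices onto $T^\perp$. So $P_\cU L$ is bounded below on $\cY$, and its range is within $O(\eps)$ of the orthogonal complement of $\cC_i$. The vectors $Tv_b$ are asymptotically orthonormal, and $P_\cU f_a=O(\eps)$.

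Use the rescaled variables $c,\hat y,\hat v,\hat Q$ defined by
\[
g=\eps\sum_{a\le s}c_af_a+\eps^2L\hat y\quad(\hat y\in\cY),\qquad v'=P_{\cU^\perp}g+\eps^2\hat v,\qquad Q=I+\eps^2\hat Q .
\]
Then $t=\eps c_s$. The Jacobian and $t^{2s-1}$ contribute $\eps^{4kK'+2k^2}$, which cancels $c_N'$. Put $F=\sum_{a\le s}c_af_a$. For bounded rescaled variables,
\[
N\Psi=\|\eps^{-1}P_\cU F+P_\cU L\hat y\|^2+\|\hat v\|^2+\tfrac12\|\eta(\hat Q)-\hat Q+Q(F)\|^2+o(1).
\]
Near the zero of $\Psi$ we have $\Psi\ge c(\|g-v'\|^2+\|Q-I\|^2+\|v'\|^4)$; to see this, pair $\eta(Q)-Q_2$ with $T$. This gives integrable domination.

Integrating over $\hat y$ leaves the squared projection of $\eps^{-1}P_\cU F$ on $\cC_i$, up to $o(1)$. By (a) it equals $\sum_{b<s}|\la\sC_b,c\ra|^2+o(1)$. Integrating over the traceless $\hat Q$ leaves $\frac12(\Tr TQ(F))^2=\frac12\|c\|^4$.

Now $v'=\eps F+O(\eps^2)$ and $P_\cU\Xi=O(\eps^2)$. The error in \eqref{Xilim} is $O(\eps)$, and $\Xi^0$ has projection $O(\eps^2)$ on $\cU^+$. These facts give (a) and (b) for $v_s=v$ and $\sC_s=c$. They also bound $|V^+|$, with $Tv_s$ added to $\cC_i$, by a polynomial in the rescaled variables and in $\|\Xi^0\|+\eps^{-2}\|P_{\cU^+}\Xi^0\|$.

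Proposition \ref{moments}(ii), with $\phi_b=Tv_b$, gives $h(V^+)=h_0\mathcal P_s(\sC^{(s)})+o(1)$ with $h_0$ measurable for the past. This proves \eqref{critlaw}. As in part (i), $h_0$ is bounded below because the total mass is one. Finally $L(v_s-\eps^2\hat y)=\eps F$, which gives the formula for $\eps L^{-1}(f_1,\dots,f_r)$.
\end{proof}

We next apply elements of $\cA$ to a vector. For a polynomial $b$, the norm $\|b(X)\|_{\rm op}$ converges to the norm of $b$ in free circular elements \cite{HT}. If $b$ is homogeneous of degree $t$, that norm is at most $C\sqrt{t+1}\,\|b\|$ \cite{KS}. So for a supercritical pencil with $a_0=I$, some fixed power of $\sum a_j\otimes X_j$ has norm below $\frac12$ with probability tending to one. Consequently:
\begin{equation}\label{approx}
\text{for $b\in\cA$, $b(X)$ is bounded and is approximated in norm by its Taylor polynomials,}
\end{equation}
uniformly in $N$ on events of probability tending to one.

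Every finite subset of $\cA$ lies in a finite-dimensional space $\cB\subset\cA$ that is stable under deleting the first letter, and whose polynomials are exactly those of degree at most some $t_0\ge1$. Fix such a $\cB$. Let the entries of the column $\vec b$ be a basis of a complement of the polynomials in $\cB$. By stability, there is a pencil $L_*$ with $a_0=I$ for which $L_*\vec b$ is polynomial of degree at most $t_0+1$. This pencil is supercritical because the coefficients of $\vec b$ decay, and a change of basis puts it in the form (sup). It has $\eta(I)>0$, since no nontrivial combination of the entries of $\vec b$ is a polynomial. We use this $L_*$ from now on, and omit it if $\cB$ consists of polynomials.

\begin{prop}\label{free}
In a good state, let $\xi\in\cU'$ be $\cF$-measurable with $\|\xi\|=1+o(1)$ and $P_\cU\xi=o(1)$. Then, for $b,b'\in\cA$,
\[
\la b(X)\xi,b'(X)\xi\ra=\la b,b'\ra+o(1),\qquad P_{\cU'}b(X)\xi=b(0)\xi+o(1).
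\]
Suppose also that $\|\sum X_ju_j\|^2\le(1+o(1))\sum\|u_j\|^2$ for $u_j\in\cU$. Then the state can be continued to a good state with $\cU^+=\cU+\cB(X)\xi$.
\end{prop}

\begin{proof}
Apply Proposition \ref{steps}(0) to the words in $X$ acting on $\xi$, in order of length. This proves the two formulas for polynomials, and \eqref{approx} extends them to $\cA$.

For the continuation, stop after the words of length $t_0$ have been added to $\cU$, and solve $L_*w=(L_*\vec b)(X)\xi$. The solution is $w=\vec b(X)\xi$. The contraction hypothesis still holds at this point, and $\sum\tilde a_j^*\tilde a_j<I$. So the compression of $L_*$ has inverse $O(1)$. Continuing with step (0) instead would show that words of length greater than $t_0+1$ are asymptotically orthogonal to the current $\cU'$. Hence $Q_2$ tends to the Gram matrix of the part of $\vec b$ of degree greater than $t_0+1$, which is positive definite. Proposition \ref{steps}(iii) applies.
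\end{proof}

\subsection{Two auxiliary propositions}

The first proposition describes the space generated by an approximate null vector of $L_j$. Elements of $\cA^k$ are rows.

\begin{prop}\label{module}
Every $B\in\cA^{k_j}$ can be written uniquely as $c+B'\Lambda_j+B''L_j$, with $c$ constant and $B',B''$ over $\cA$. Give $\cM_j=\cA^{k_j}/\cA^{k_j}L_j$ the norm $\|[B]\|^2=\|c\|^2+\|B'\|^2$. Also put $\cM_0=\cA^{k_0}$, for any fixed $k_0$, with the $\ell^2$ norm. Then:

(i) $\|\sum_lx_ly_l\|^2\le\sum_l\|y_l\|^2$ for $y_1,\dots,y_d\in\cM_j$.

(ii) For $1\le i\le n$, the kernel of $L_i$ on $\C^{k_i}\otimes\cM_j$ is $\C[I]$ if $j=i$, and is zero otherwise.

(iii) If $L_i$ is critical and $j\ne i$, the compression of $L_i$ to $\C^{k_i}\otimes\cU_j$ is invertible for every finite-dimensional subspace $\cU_j\subset\cM_j$.
\end{prop}

\begin{proof}
Let $a_l,b_l$ belong to $L_j$, and write $B=B(0)+\sum(\partial_lB)x_l$. The decomposition is equivalent to $c=B(0)-B''(0)a_0$ together with
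\[
B''=\sum_l(\partial_lB-(\partial_lB'')a_0)a_l^*,\qquad B'=\sum_l(\partial_lB-(\partial_lB'')a_0)b_l^* .
\]
The map $\Gamma B=-\sum(\partial_lB)a_0a_l^*$ preserves finite-dimensional spaces of rows whose entries range over a $\partial$-stable space. It satisfies $\|\Gamma^tB\|^2\le\sum_{s\ge t}\|B_{(s)}\|^2\to0$. So $I-\Gamma$ is bijective on $\cA^{k_j}$, which gives existence and uniqueness.

By \eqref{xj}, in $\cM_j$ we have
\begin{equation}\label{action}
x_l(c+B'\Lambda)=-ca_l^*a_0+(cb_l^*+x_lB')\Lambda .
\end{equation}
Since $\|a_0\|_{\rm op}\le1$ and $\mathbf a,\mathbf b$ together form a unitary matrix, (i) follows. For $j=0$ it is an equality.

For (ii), let $a_l'$, $T$, $T'$ belong to $L_i$. Suppose that $\beta=\sum_\omega\beta_\omega x^\omega$ is a column over $\cA$ and that $L_i\beta$ is constant. Then $a_0'\beta_{l\omega}=-a_l'\beta_\omega$. The normal form gives
\[
\|T^{1/2}\beta_\omega\|^2=\sum_l\|T'^{1/2}a_l'\beta_\omega\|^2=\sum_l\|a_0'T^{1/2}\beta_{l\omega}\|^2\le\sum_l\|T^{1/2}\beta_{l\omega}\|^2 .
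\]
The norms of the homogeneous parts of $T^{1/2}\beta$ are thus nondecreasing, so $\beta=0$. This settles $j=0$.

For $j\ge1$, suppose that $L_i(c+B'\Lambda)=0$ in $\C^{k_i}\otimes\cM_j$. By \eqref{action},
\[
L_iB'=-\sum a_l'cb_l^*,\qquad a_0'c=c'a_0,\qquad\text{where } c'=\sum a_l'ca_l^* .
\]
The first equation gives $B'=0$, and then $a_l'c=c'a_l$ for $l\ge1$. Schur's lemma gives (ii).

For (iii), conjugate $L_i$ by $T^{1/2}$ to $I+\sum\tilde a_lx_l$. By (i), $\sum\tilde a_lx_l$ is a contraction. A vector killed by the compression is therefore killed by $L_i$ itself, and (ii) applies.
\end{proof}

The second proposition recovers singular values from samples.

\begin{prop}\label{sample}
Let $T_N$ be random matrices, and let $\mathsf g_1,\mathsf g_2,\dots$ be independent standard complex Gaussian vectors, independent of $T_N$. Suppose that for every $r$ the Gram matrix $G_{N,r}$ of $T_N\mathsf g_1,\dots,T_N\mathsf g_r$ converges in law to some $G_r$.

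If $\lambda_{\min}(G_r)\to0$ in probability as $r\to\infty$, then the decreasing singular values of $T_N$ converge in law in $\ell^2$. If the $G_r$ are the corresponding Gram matrices of a random Hilbert--Schmidt operator $\sT$, then this condition holds and the limit is the singular value sequence of $\sT$.
\end{prop}

\begin{proof}
By the Paley--Zygmund inequality for $\|T_N\mathsf g_1\|^2$, the norm $\|T_N\|$ is tight. Given $T_N$,
\[
\E\Big\|\frac1r\sum_{a\le r}T_N\mathsf g_a\mathsf g_a^*T_N^*-T_NT_N^*\Big\|^2=\frac{\|T_N\|^4}r .
\]
By the Hoffman--Wielandt inequality, the squared singular values $d_b^2$ of $T_N$ are therefore close in $\ell^2$ to the spectrum of $G_{N,r}/r$, uniformly in $N$. So they converge in law in $\ell^2$, to the limit of the spectra of $G_r/r$.

The singular values with $b>b_0$ contribute a positive semidefinite summand to $G_{N,r}$. It has conditional mean $(\sum_{b>b_0}d_b^2)I$ and conditional variance at most $r^2\|T_N\|^4/b_0$. Hence
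\[
\sum_{b>b_0}d_b^2\le\lambda_{\min}(G_{N,r})+O(rb_0^{-1/2}).
\]
The tails are thus uniformly small, and $(d_b)$ converges in law in $\ell^2$.

For the last statement, choose a unit combination of $\mathsf g_1,\dots,\mathsf g_r$ orthogonal to the first $r-1$ right singular vectors of $\sT$. This shows that the conditional mean of $\lambda_{\min}(G_r)$ is at most $\sum_{b\ge r}d_b(\sT)^2$. The first display, applied to $\sT$, identifies the limit.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Step 1: partial fractions.} Take an admissible expression for $R$, and let $k_0$ be the number of columns of $R$. Absorbing constant matrices, we may assume that its pencils are $L_1,\dots,L_n$, in normal form. Call a matrix \emph{reduced} at $j\ge1$ if it has the form $c+B'\Lambda_j$; at $j=0$ every matrix over $\cA$ is reduced.

For $i\ge1$ and $j\ge0$, choose reduced matrices that form a basis of $\cA^{k_i\times k_j}$ modulo
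\begin{equation}\label{cob}
L_i\cA^{k_i\times k_j}+\cA^{k_i\times k_j}L_j,
\end{equation}
the second summand being absent for $j=0$. Call them \emph{arrows} from $j$ to $i$. In each term \eqref{term}, expand $B_0,\dots,B_{t-1}$ in arrows and reduce $B_t$. Every remainder cancels one inverse. By induction on $t$ we reach a finite admissible expression
\begin{equation}\label{pf}
R=\sum_\pi E_\pi L_{i_t}^{-1}B_{\alpha_t}\cdots L_{i_1}^{-1}B_{\alpha_1}.
\end{equation}
Here $\pi=(\alpha_1,\dots,\alpha_t)$ runs over distinct paths from $0$, possibly empty, and $E_\pi$ is reduced.

Let $\gamma'$ be the largest weight of a path with $E_\pi\ne0$. It does not exceed the largest weight in the original expression. We prove the theorem with $\gamma'$ in place of $\gamma$. This shows that $\gamma'$ does not depend on the expression, so that $\gamma'=\gamma$. The case $\gamma'=0$ is \eqref{approx}, so let $\gamma'>0$.

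Discard the unused arrows. Choose $\cB$ containing the entries of the matrices $B'$ of all arrows and all $E_\pi$, and the entries of those that start at $0$. Put
\[
\cU_j=\{c+B'\Lambda_j:\ B'\text{ over }\cB\}\subset\cM_j,\qquad \cU_0=\cB^{k_0}\subset\cM_0 .
\]
Define $\|\cdot\|_*$ on $\C^{k_i}\otimes\cM_j$ by \eqref{star}, with $\cU_j$ in place of $\cU$.

For a combination $B$ of arrows from $j$ to $i$, put $\bar B=[B]-L_iy$ with $y\in\C^{k_i}\otimes\cU_j$ chosen as follows. If $i$ is subcritical, $\bar B$ is to be $*$-orthogonal to $L_i(\C^{k_i}\otimes\cU_j)$. If $i$ is critical, $\bar B$ is to be orthogonal to $\C^{k_i}\otimes\cU_j$. This is possible by Proposition \ref{module}(iii), since admissibility gives $j\ne i$.

If $\bar B=0$, then $B$ lies in \eqref{cob}. So $\|\bar B\|_*$ is a norm on the span of the arrows. After a linear change of the arrows and of the $E_\pi$, the $\bar B_\alpha$ with given endpoints are $*$-orthonormal.

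\emph{Step 2: a universal recursion.} Let $e_1,\dots,e_{r_0}\in\C^{k_0}\otimes\C^N$ be independent of $X$, with asymptotically orthonormal components. For a path $\pi$ from \eqref{pf} or an initial segment of one, and for $a\le r_0$, we define $w_\nu$ with $\nu=(\pi,a)$. For the empty path $w_\nu=e_a$. If $\nu$ extends $\mu$ by an arrow $\alpha$ ending at $i$, then
\[
f_\nu=B_\alpha(X)w_\mu,\qquad w_\nu=N^{-\wt(i)}L_i^{-1}f_\nu .
\]
Order the indices so that each follows its initial segments, and so that those ending at a given critical vertex are consecutive. To do so, sort first by the last critical vertex visited, and then by the number of steps taken after it. Admissibility makes this order consistent.

We compute the $w_\nu$ in this order, treating all indices at a critical vertex in one run. After each subcritical solve and each critical run we maintain a good state, and vectors $v_{j,s}\in\C^{k_j}\otimes\C^N$ for $s\le r_j$, with $v_{0,a}=e_a$ and the following properties.
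\begin{itemize}
\item[(A)] The $w_\nu$ ending at $j$ are $\sum_s\hat w_{\nu,s}v_{j,s}$. The matrix with columns $\hat w_\nu$ is triangular, and it and its inverse are $O(1)$. For $j\ge1$, $L_jv_{j,s}=o(1)$.
\item[(B)] Let $\iota$ send a reduced row $B$ in the $s$th copy of $\cM_j$ to $B(X)v_{j,s}$. Then $\iota$ maps $\bigoplus_j\cU_j^{r_j}$ onto $\cU$, and it is asymptotically isometric on $\bigoplus_j(\cU_j+\sum_lx_l\cU_j)^{r_j}$.
\end{itemize}
By (A), $X_l\iota=\iota x_l+o(1)$. We start with $\cU=0$ and with $\cU'$ spanned by the components of the $e_a$. Applying Proposition \ref{free} to each of these components gives (A) and (B).

For $\nu$ as above, let $\hat f_\nu=\delta_\alpha\otimes\hat w_\mu$, where the $\delta_\alpha$ are orthonormal symbols. By (A), the $\hat f_\nu$ with a common endpoint are linearly independent, and their Gram matrix has inverse $O(1)$.

Suppose that the next index $\nu$ ends at a subcritical $i$, and let $\nu_1,\dots,\nu_{r-1}$ be the earlier indices ending there. Let $\cY\subset\C^{k_i}\otimes\cU$ be the image under $\iota$ of the orthogonal complement of the copies of $[I]$ at $i$. By Proposition \ref{module}(ii), $L_i$ is bounded below on $\cY$. Moreover
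\[
\cR_i=L_i\cY\oplus\operatorname{span}(f_{\nu_1},\dots,f_{\nu_{r-1}}).
\]
By (B) and the orthonormality of the arrows, the $*$-Gram matrix of $f_{\nu_1},\dots,f_{\nu_{r-1}},f_\nu$ modulo $L_i\cY$ is that of the corresponding $\hat f$, up to $o(1)$.

Let $\sum\beta_s\hat f_{\nu_s}$ be the projection of $\hat f_\nu$ on the span of the earlier $\hat f_{\nu_s}$, and let $\lambda$ be the distance to that span. Apply Proposition \ref{steps}(i) to the normalised part of $f_\nu$ that is $*$-orthogonal to $\cR_i$. The map $N^{-1/2}L_i^{-1}$ sends $f_{\nu_s}$ to $w_{\nu_s}$, and it is $o(1)$ on $L_i\cY$. So (A) holds with a new vector $v_{i,r}=v+o(1)$, and
\begin{equation}\label{recsub}
\hat w_\nu=\sum_{s<r}\Big(\beta_s-\frac{\lambda\zeta_s}{\mathsf s}\Big)\hat w_{\nu_s}+\frac\lambda{\mathsf s}\,\delta_r+o(1).
\end{equation}
Here $\delta_r$ is the $r$th coordinate vector. In the limit, $\mathsf s^2$ has the Gamma law of shape $r$, and $\sum\zeta_s\hat f_{\nu_s}$ is an independent standard Gaussian vector in the span of the $\hat f_{\nu_s}$.

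Suppose instead that the next indices $\nu_1,\dots,\nu_r$ are those ending at a critical $i$. By (B) and Proposition \ref{module}(iii), the compression of $L_i$ has inverse $O(1)$. So there are $y_s=O(1)$ in $\C^{k_i}\otimes\cU$ such that $f_{\nu_s}-L_iy_s$ is orthogonal to $\C^{k_i}\otimes\cU$. The $*$-Gram matrix of these differences is, up to $o(1)$, that of the $\hat f_{\nu_s}$. Write the latter as $\mathsf E^*\mathsf E$, with $\mathsf E$ upper triangular with positive diagonal. Orthonormalise the differences and apply Proposition \ref{steps}(ii). Then (A) holds with $v_{i,s}=v_s+o(1)$, and
\begin{equation}\label{reccrit}
(\hat w_{\nu_1},\dots,\hat w_{\nu_r})=\sC^{-1}\mathsf E+o(1).
\end{equation}

In both cases, the components of the new $v_{i,s}$ and $\Lambda_iv_{i,s}$ are fresh. Apply Proposition \ref{free} to each component of each new $\Lambda_iv_{i,s}$ in turn. Its contraction hypothesis follows from Proposition \ref{module}(i) and the convergence of Gram matrices already obtained. This restores (B).

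Formulas \eqref{recsub} and \eqref{reccrit} show that the $\hat w_\nu$ converge jointly in law. The limit depends only on the labelled multigraph, the paths, their order and $r_0$. In the limit, the vectors with a common endpoint are almost surely linearly independent. We keep the notation $\hat w_\nu$ for the limit.

\emph{Step 3: the two basic sequences.} Apply Step 2 to $x_1^{-1}$ and to $(1-x_1)^{-1}$, with $e_a=N^{-1/2}\mathsf g_a$. The limiting Gram matrix of $r$ samples has least eigenvalue at most $\mathsf s^{-2}$ in the first case, where $\mathsf s^2$ has the Gamma law of shape $r$. In the second case the least eigenvalue is $\|\sC\|_{\rm op}^{-2}$.

Doubling the last column of $\sC$ increases $\sC\sC^*$, and hence $\mathcal P_r(\sC)$. By \eqref{critlaw},
\[
\mathbb P(\|\sC\|_{\rm op}\le\theta)\le2^{2-4r}e^{11\theta^4}.
\]
So in both cases the least eigenvalue tends to zero as $r\to\infty$. Proposition \ref{sample} shows that $D^{\rm sub}$ and $D^{\rm crit}$ exist as limits in $\ell^2$.

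\emph{Step 4: identification.} Apply Step 2 to a reference model with the same multigraph, paths and order. It has one variable $y_i$ for each vertex $i\ge1$ and one variable $z_\alpha$ for each arrow. Put $L_i=y_i$ at a subcritical vertex, $L_i=1-y_i$ at a critical vertex, and $B_\alpha=z_\alpha$. Let $k_0=1$, let the $e_a$ be deterministic and orthonormal, and let $\cB$ be the polynomials of degree at most one. These arrows are $*$-orthonormal, so the limit law of the $\hat w_\nu$ is the same as for $R$.

In the reference model, take singular value decompositions $L_i(X)=U_i\Sigma_iV_i^*$. Let $Z_\alpha$ be the matrix substituted for $z_\alpha$. The matrices $\sqrt NU_i^*Z_\alpha V_j$, and for arrows from $0$ the vectors $\mathsf g_{\alpha,a}=\sqrt NU_i^*Z_\alpha e_a$, have i.i.d.\ standard Gaussian entries independent of the $\Sigma_i$. So $V_{i_t}^*w_{(\pi,a)}$ is exactly
\begin{equation}\label{chain}
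D_{i_t}G_{\alpha_t}\cdots G_{\alpha_2}D_{i_1}\mathsf g_{\alpha_1,a},
\end{equation}
with $N^{-1/2-\wt(i)}\Sigma_i^{-1}$ in place of $D_i$.

For deterministic diagonal matrices in the $t$ positions, Wick's formula and the Cauchy--Schwarz inequality bound the mean square norm of \eqref{chain} by $t!\prod_s\|D_{i_s}\|^2$, even when arrows repeat. The expression is multilinear in these matrices. So it is well defined and continuous in probability for Hilbert--Schmidt $D_i$, and the same is true of $\sT_\pi$. By Step 3, the Gram matrices of the $\hat w_\nu$ at each endpoint jointly have the law of those of the vectors \eqref{chain}.

Return to $R$, with $e_a=N^{-1/2}\mathsf g_a$ and $T_N=N^{-1/2-\gamma'}R(X)$. By \eqref{pf} and (B),
\[
T_N\mathsf g_a=\sum_{\wt(\pi)=\gamma'}E_\pi(X)w_{(\pi,a)}+o(1).
\]
The Gram matrix of these vectors converges in law to that of $\sum_\pi[E_\pi]\otimes\hat w_{(\pi,a)}$, with different endpoints placed in orthogonal spaces. This has the law of the Gram matrix of Gaussian samples of
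\[
\sT=\sum_{\wt(\pi)=\gamma'}[E_\pi]\,\delta_{\alpha_1}^*\otimes D_{i_t}G_{\alpha_t}\cdots G_{\alpha_2}D_{i_1}.
\]
Summing over $\alpha_1$ defines the matrices $c_\pi$ of the theorem, and Proposition \ref{sample} gives the convergence. Some $[E_\pi]$ in this sum is nonzero, and the $\hat w_\nu$ at each endpoint are linearly independent. So any number of samples of $\sT$ are linearly independent, and $\sT$ has infinite rank.

Finally, if $\gamma(P^{-1})=0$, then $\mathbf L^{-1}$ has entries in $\cA$. So do the inverses of its diagonal blocks, and every factor of $P$ is supercritical. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{prod}]
Let $L_i$ be the factor of $p_i$. Since $\det p_i(X)$ is proportional to $\det L_i(X)$, the $L_i$ are pairwise inequivalent. From $p_i\oplus I=U(L_i\oplus I)V$ we get
\[
p_i^{-1}=A_i+C_iL_i^{-1}B_i,
\]
with polynomial $A_i,B_i,C_i$. The entries of $C_iL_i^{-1}$ lie in $p_i^{-1}\cA$, and those of $L_i^{-1}B_i$ lie in $\cA p_i^{-1}$. The only term of weight $M/2-M_c/4$ in the resulting expression for $p^{-1}$ is
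\[
q_M^{-1}C_ML_M^{-1}(B_Mq_{M-1}^{-1}C_{M-1})L_{M-1}^{-1}\cdots L_1^{-1}B_1q_0^{-1}.
\]

If $B_{i+1}q_i^{-1}C_i$ lies in the space \eqref{cob} for the pair $(i+1,i)$, then $p_{i+1}^{-1}q_i^{-1}p_i^{-1}\in\cA p_i^{-1}+p_{i+1}^{-1}\cA$, and \eqref{link} fails. If $B_1q_0^{-1}$ is a right multiple of $L_1$, then $p_1^{-1}\in\cA$, contrary to $\kappa(p_1)\le1$. The last coefficient is handled in the same way.

So under \eqref{link} the top weight part of \eqref{pf} is a tensor product of nonzero classes. A linear combination of independent $G_\alpha$ is a multiple of a single one, so $\sT$ has the stated form. If \eqref{link} fails at $i$, then $p^{-1}$ is a sum of two products, each missing $p_i^{-1}$ or $p_{i+1}^{-1}$. Its pole order is then smaller.

Part (iii) is \eqref{approx}. For (i) and (ii), apply what we have proved to $x_1\cdots x_M$ and to $x_1\cdots(1-x_i)\cdots x_M$, where $i$ is the position of the critical factor. Both satisfy \eqref{link}. To see this, evaluate at the origin in the first case, and at the $i$th coordinate vector in the second. So, up to a constant, $p$ has the same limit as the corresponding product.

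The limit of the first product is \eqref{meijer} by \cite{KZ}. The singular value law of the second does not depend on $i$, because independent bi-unitarily invariant square matrices commute in law \cite{IK}. Its limit is given by the critical case of \cite{FL}, with square matrices, $\tau=0$ and no finite rank perturbation.
\end{proof}

\section{Examples and Hermitised products}\label{s4}

Elements of $\cA$ can be evaluated at any tuple of matrices $\mathsf x$ with $\sum\mathsf x_j\mathsf x_j^*\le I$, since $\|b_{(t)}(\mathsf x)\|_{\rm op}\le\|b_{(t)}\|$. So \eqref{link} holds at $i$ if there are such a tuple and vectors $u,v$ with
\[
u^*p_{i+1}(\mathsf x)=0,\qquad p_i(\mathsf x)v=0,\qquad u^*q_i(\mathsf x)^{-1}v\ne0 .
\]

\medskip\noindent\textbf{Example 1.} Let $p=(xy-yx)(z-xy-yx)$ with $z\in\C$. Both factors are irreducible. The first is subcritical, and by \eqref{radius} the second has $\kappa^2=|z|/\sqrt2$. In an orthonormal basis $u,u_1,u_2$ of $\C^3$, put
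\[
\mathsf x=\lambda\big(2^{-1/2}uu_1^*+u_2u^*\big),\qquad \mathsf y=\lambda\big(2^{-1/2}uu_2^*+u_1u^*\big),\qquad\lambda^2=z/\sqrt2 .
\]
This pair, with $v=u$, verifies \eqref{link} for $|z|\le\sqrt2$. Theorem \ref{prod} then gives three regimes.
\begin{center}
\begin{tabular}{lll}
$|z|<\sqrt2$: & $s_1\asymp N^{-3/2}$, & the Meijer $G$-kernel $K_2$;\\
$|z|=\sqrt2$: & $s_1\asymp N^{-5/4}$, & the critical kernel of \cite{FL} with two factors;\\
$|z|>\sqrt2$: & $s_1\asymp N^{-1}$, & the Bessel kernel $K_1$.
\end{tabular}
\end{center}

\noindent\textbf{Example 2.} The additive rule can fail. For $p=x(1+yx)$, the factors are subcritical and critical, but $1=(1+yx)-y\cdot x$. So \eqref{link} fails, and $\gamma(p^{-1})=\frac12$ rather than $\frac34$. For a repeated subcritical factor, the same operators recur in the limit: $X_1^M$ has $\gamma=M/2$, and $\sT$ is a multiple of $D(GD)^{M-1}$ with a single $D$ and a single $G$.

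\medskip
We finish with the Hermitised product. The comparison below holds for every $H$, and so for a GUE matrix with a source of any strength.

\begin{prop}\label{hermprop}
Let $p$ be as in Theorem \ref{prod}(i), multiplied by a constant so that $c=1$. Let $H$ be an almost surely invertible Hermitian random matrix independent of $X$, and put $\theta_N=N^M(\|H^{-1}\|+|\Tr H^{-1}|)$. Then $p(X)^*Hp(X)$ and $W_M$ can be coupled so that the ordered eigenvalue vectors of their inverses are at Euclidean distance $o(\theta_N)$.
\end{prop}

\begin{proof}
The law of $p(X)$ is invariant under unitary conjugation. So the eigenvalues of $(p(X)^*Hp(X))^{-1}$ have the law of those of $N^{M+1}DU^*H^{-1}UD$. Here $D$ lists the singular values of $N^{-(M+1)/2}p(X)^{-1}$, and $U$ is Haar distributed and independent of $D$ and $H$. The same holds for $W_M$, with a matrix $D'$.

By Theorem \ref{prod} we can couple $D$ and $D'$ so that $\|D-D'\|=o(1)$ and $\|D\|=O(1)$. Use the same $U$ and $H$ for both. Given $H$, every entry of $N^{M+1}U^*H^{-1}U$ has second moment at most $2\theta_N^2$. So the two matrices differ by $o(\theta_N)$ in Hilbert--Schmidt norm, and the Hoffman--Wielandt inequality applies.
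\end{proof}

The one case left open for polynomials without adjoints is that of a repeated critical factor, as in $(I-X_1)^2$. There the left and right singular vectors of the factor are expected to have overlaps of order $N^{-1/4}$ rather than $N^{-1/2}$. We therefore expect an additional contribution to the exponent, but we have not proved this.

\end{document}
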